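\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]

\title{Global-in-time smooth solutions for the 3D full compressible Navier--Stokes system with hard-sphere shear viscosity and arbitrarily large initial data}
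\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1962, Nash proved that the equations of a viscous heat-conducting gas have smooth solutions for a short time. Whether large three-dimensional solutions stay smooth is a basic question of the subject. For isentropic flows it was recently answered positively in the presence of a capillary stress that makes the density diffuse. In this paper we obtain a positive answer without capillarity or any other added term, by using the growth of viscosity with temperature. We consider an ideal polytropic gas on the 3D torus with constant heat conductivity, the hard-sphere shear viscosity $\mu=\mu_0\sqrt\theta$, and a second viscosity $\lambda=\nu\mu+\lambda_0\rho^\beta$ of Vaigant--Kazhikhov type, where $\nu$ and $\beta$ exceed two absolute constants. We prove that all smooth initial data with positive density and temperature generate a unique global smooth solution. No smallness or symmetry is assumed, and the conditions on the coefficients do not involve the data. To our knowledge, this is the first such result for a three-dimensional compressible Navier--Stokes system.
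\end{abstract}

\tableofcontents

\section{Introduction}
We study the full compressible Navier--Stokes system
\begin{equation}\label{NS}
\left\{
\begin{array}{l}
\rho_t+\dv(\rho u)=0,\\[2pt]
(\rho u)_t+\dv(\rho u\otimes u)+\nabla P=\dv(2\mu\D u)+\nabla(\lambda\dv u),\\[2pt]
c_v\big((\rho\theta)_t+\dv(\rho\theta u)\big)+P\dv u=\kappa\Delta\theta+2\mu|\D u|^2+\lambda(\dv u)^2.
\end{array}
\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the absolute temperature $\theta$. The pressure is $P=R\rho\theta$, and $R,c_v,\kappa$ are positive constants. We denote by $\D u$ and $\A u$ the symmetric and skew parts of the matrix $(\nabla u)_{ij}=\partial_ju_i$.

The local theory of \eqref{NS} goes back to Nash \cite{Nash}. Global regular solutions were found by Kazhikhov--Shelukhin \cite{KS} for large data in one dimension, and by Matsumura--Nishida \cite{MN} near equilibrium in three dimensions. For large three-dimensional data there are weak solutions under suitable constitutive laws; see Feireisl--Novotn\'y \cite{FN}. Regularity cannot be expected for all laws: Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} constructed imploding solutions of the 3D isentropic system with constant viscosities. The natural question is therefore whether the dependence of the coefficients on the state of the gas can prevent singularities.

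In two dimensions it can. Vaigant--Kazhikhov \cite{VK} proved global regularity for barotropic flows with constant $\mu$ and $\lambda=\rho^\beta$, $\beta>3$. The exponent was lowered to $\beta>4/3$ by Huang--Li \cite{HL}, to $\beta>1$ by Fan--Jiang--Li--L\"u \cite{FJLL}, and to $\beta=1$ in \cite{FHL,LLY}. Lei--Song \cite{LS} treated the two-dimensional heat-conducting system with constant $\mu$, density-dependent $\lambda$, and a conductivity that is a power of $\theta$. For viscosities obeying the Bresch--Desjardins relation \cite{BD}, large smooth solutions are known under spherical or axial symmetry \cite{CZZ,HLM,HMZ1}.

In three dimensions and without symmetry, the known results for arbitrary data concern the Navier--Stokes--Korteweg system. Huang--Meng--Zhang \cite{HMZ2} treated the quantum case. Gu--Huang--Meng--Zhou \cite{GHMZ}, whose work is our starting point, treated a family of power laws; see also \cite{HLZ,HM}. In these papers an effective velocity turns the continuity equation into a parabolic equation. The capillarity must be comparable to the viscosity, and the argument is lost when it is removed.

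Viscous heating suggests a different mechanism. The viscosity of a gas increases with temperature, like $\sqrt\theta$ for hard spheres \cite{CC}, so strong shear makes the gas more viscous. Tarfulea \cite{Ta} used this effect to bound a weighted enstrophy a priori in two 3D model problems. He required the conductivity to dominate the viscosity and, in the incompressible model, assumed a Muckenhoupt bound on the temperature. Mucha--\'Swierczewska-Gwiazda \cite{MS} obtained global regular incompressible flows when the initial temperature is large enough. The purpose of this paper is to show that viscous heating, together with a Vaigant--Kazhikhov bulk viscosity, gives global regularity for \eqref{NS} with no condition on the size of the data.

We assume that
\begin{equation}\label{coef}
\mu=\mu_0\sqrt\theta,\qquad \lambda=\nu\mu+\lambda_0\rho^\beta,
\end{equation}
with positive constants $\mu_0,\nu,\lambda_0,\beta$, and we prescribe
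\begin{equation}\label{data}
(\rho,u,\theta)(x,0)=(\rho_0,u_0,\theta_0)(x),\qquad x\in\T^3=\mathbb R^3/\mathbb Z^3.
\end{equation}
We write $\int f=\int_{\T^3}f\,dx$ and $\|f\|_p=\|f\|_{L^p(\T^3)}$. For a ball $B$, the concentric ball with $a$ times the radius is $aB$, and
\[
(f)_B=\frac1{|B|}\int_Bf\,dx,\qquad [f]_{p,B}=\big((|f|^p)_B\big)^{1/p}.
\]

Our main result is the following.

\begin{thm}\label{main}
There are absolute constants $\nu_0\ge1$ and $\beta_0\ge1$ with the following property. Let
\begin{equation}\label{param}
R,\ c_v,\ \kappa,\ \mu_0,\ \lambda_0>0,\qquad \nu\ge\nu_0,\qquad \beta\ge\beta_0,
\end{equation}
and let
\begin{equation}\label{reg}
(\rho_0,u_0,\theta_0)\in C^\infty(\T^3),\qquad \rho_0>0,\qquad\theta_0>0.
\end{equation}
Then the problem \eqref{NS}--\eqref{data} has a unique solution $(\rho,u,\theta)\in C^\infty(\T^3\times[0,\infty))$ with $\rho,\theta>0$. In particular, for every $T<\infty$,
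\[
C(T)^{-1}\le\rho\le C(T),\qquad C(T)^{-1}\le\theta\le C(T)\qquad\text{on }\T^3\times[0,T].
\]
\end{thm}

\begin{rmk}
In contrast with \cite{GHMZ,HMZ2}, the continuity equation remains hyperbolic, the energy equation is included, and every adiabatic exponent $\gamma=1+R/c_v>1$ is allowed. Data independent of $x_3$ with vanishing third velocity component give the same theorem on $\T^2$.
\end{rmk}

\begin{rmk}
Each restriction in \eqref{param} is used once. The condition $\nu\ge\nu_0$ enters the local stress estimate, Proposition \ref{P-local}. The condition $\beta\ge\beta_0$ enters the last step of the density bound, Proposition \ref{P-rho}. Both constants are fixed before the data are chosen, so the Reynolds and Mach numbers are arbitrary. We have not computed their values.
\end{rmk}

\begin{rmk}
Only the shear viscosity in \eqref{coef} follows the hard-sphere law. Our proof does not cover a conductivity proportional to $\sqrt\theta$ or zero bulk viscosity. Nor does it settle the non-symmetric problem for Bresch--Desjardins viscosities, which is stated as open in \cite{GHMZ}.
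\end{rmk}

Replacing $\theta$ by $\mu_0^2\theta$ changes only $R,c_v,\kappa$, so from now on $\mu=\sqrt\theta$. A dot denotes the material derivative $\partial_t+u\cdot\nabla$. We set
\begin{gather*}
U=\nabla u,\qquad D=\D u,\qquad d=\dv u,\qquad \eta=\lambda_0\rho^\beta,\qquad \psi=\dot\theta/\theta,\\
F=\lambda d,\qquad \St=2\mu D+(F-P)\I,\qquad Q=2\mu|D|^2+\lambda d^2,\qquad \Sigma=\mu|U|+|F|+P.
\end{gather*}
Then \eqref{NS} becomes
\begin{equation}\label{NS2}
\left\{
\begin{array}{l}
\dot\rho=-\rho d,\\
\rho\dot u=\dv\St,\\
c_v\rho\dot\theta=\kappa\Delta\theta+Q-Pd.
\end{array}
\right.
\end{equation}

Section 2 explains the proof. Section 3 contains the local theory and a continuation criterion, and Section 4 the energy estimates. The density bounds, which are the main part of the work, are proved in Section 5. Section 6 gives the higher-order estimates, and Section 7 proves Theorem \ref{main}. The Appendix states the tools that we quote and derives three formulas.

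\section{Main strategy}
This section is only a guide, and the proofs do not depend on it. The central quantity is
\begin{equation}\label{X}
X(t)=1+\int\rho\big(|\dot u|^2+\theta\psi^2\big).
\end{equation}
We bound $X$ by $CM^n$, where $M$ is the maximum of the density and $n$ does not depend on $\beta$. This gives $M^\beta\le CM^{n}$ with another such $n$, and hence a bound for $M$ when $\beta$ is large. Closing an estimate by tracking powers of a supremum is familiar from \cite{HL,GHMZ}.

\subsection{Viscous heating}
If we ignore conduction and pressure, the temperature equation gives $c_v\rho\dot\mu\ge|D|^2$. Since $\theta\psi^2=4\dot\mu^2$, the quantity $X$ should control $\int|D|^4$. This is much stronger than what $\dot u$ alone provides, and it recalls the shear-thickening fluids of Ladyzhenskaya \cite{La}.

We estimate $X$ by taking material derivatives of the equations, as Hoff \cite{Ho} did. The term containing $\dot\mu$ in the momentum equation and the term containing $\dot Q$ in the temperature equation are both of top order. They cancel when the momentum equation is tested with $\dot u$ and the temperature equation with $\psi/4$. We use the slightly modified functional $\int\rho\theta\Phi(\psi)$, where $\Phi$ is a logarithmic perturbation of $\psi^2/8$. This leaves a positive term that controls $\int Q\psi^2$ up to a logarithm. Conduction dissipates this functional by the usual relative entropy computation \cite{MMP}. The spatial analogue $\int|\nabla\theta|^2/\theta$ was used in thermoelasticity by Bies--Cie\'slak \cite{BC}.

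\subsection{Local bounds for the stress}
With conduction, $\dot\mu$ controls only local averages of $|D|^2$. At each time we cover the torus by the largest balls on which the material derivatives are small perturbations. The construction is modelled on Shen's critical radius for Schr\"odinger operators \cite{Sh95}. On these balls $\theta$ is nearly superharmonic. Hence $\mu$ is automatically a Muckenhoupt weight there, and the Stokes system with viscosity $\mu$ has an $L^4$ theory. The resulting estimate needs no continuity of $\lambda$ and depends only linearly on its mean value.

\subsection{The density}
The Vaigant--Kazhikhov argument bounds $\rho^\beta$ in $L^\infty_tL^{5/3}_x$ by a power of $M$ that does not depend on $\beta$. Since $5/3>3/2$, this bound is subcritical for the parabolic scaling. After summation over the balls, every error term in the equation for $X$ is at most a power less than one of the dissipation. Young's inequality then closes the estimate. Gr\"onwall's inequality, which would be exponential in $M$, is not used until $M$ has been bounded.

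\section{Local well-posedness of solutions}
The following result is classical; see \cite{Nash,VH,MN}.

\begin{lema}\label{L-loc}
Let $k\ge4$, $(\rho_0,u_0,\theta_0)\in H^k$ and $\rho_0,\theta_0\ge c_0>0$. There is $T_0>0$, depending only on $k$, $c_0$, the coefficients and the $H^k$ norm of the data, such that \eqref{NS}--\eqref{data} has a unique solution with $\rho,\theta>0$, $(\rho,u,\theta)\in C([0,T_0];H^k)$ and $(u,\theta)\in L^2(0,T_0;H^{k+1})$.
\end{lema}

\begin{lema}\label{L-cont}
Suppose that such a solution exists on $[0,T^*)$, where $T^*<\infty$, and that
\begin{equation}\label{crit}
\sup_{t<T^*}\|(\rho,\rho^{-1},\theta,\theta^{-1},u)\|_\infty+\int_0^{T^*}\|\nabla(u,\theta)\|_\infty^2\,dt<\infty.
\end{equation}
Then it extends beyond $T^*$ in the same class.
\end{lema}

\begin{proof}
Let $V=(u,\theta)$ and $Z=(\rho,u,\theta)$. The expressions
\[
u_t-\dv\Big(\frac\mu\rho\nabla u\Big)-\nabla\Big(\frac{\mu+\lambda}\rho\dv u\Big),\qquad
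\theta_t-\dv\Big(\frac\kappa{c_v\rho}\nabla\theta\Big)
\]
are sums of terms $\phi(Z)\partial Z$ and $\phi(Z)\partial Z\,\partial V$ with smooth $\phi$. Apply $\nabla^k$, multiply by $\nabla^kV$ and integrate by parts once. Besides the dissipation, we obtain integrals of $\nabla^{k+1}V$ against $\nabla^{k-1}(\phi(Z)\partial Z)$ and against products
\[
\phi(Z)\,\nabla^{i_1}Z\cdots\nabla^{i_l}Z\ \nabla^{k-i+1}V,\qquad 1\le i=i_1+\dots+i_l\le k.
\]
By the Gagliardo--Nirenberg inequality, the $L^2$ norms of these two kinds of terms are at most
\[
C\|\nabla^kZ\|_2\qquad\text{and}\qquad C\big(\|\nabla V\|_\infty\|\nabla^kZ\|_2\big)^{i/k}\|\nabla^{k+1}V\|_2^{1-i/k}.
\]
The continuity equation gives
$\frac d{dt}\|\nabla^k\rho\|_2\le C\|\nabla u\|_\infty\|\nabla^k\rho\|_2+C\|\nabla^{k+1}u\|_2$.
By Young's inequality,
\[
\frac d{dt}\|\nabla^kZ\|_2^2\le C\big(1+\|\nabla V\|_\infty^2\big)\|\nabla^kZ\|_2^2 .
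\]
Thus the $H^k$ norm stays bounded, and Lemma \ref{L-loc} applies near $T^*$.
\end{proof}

For data satisfying \eqref{reg}, the maximal time $T^*$ is therefore independent of $k$, and the solution is smooth on $\T^3\times[0,T^*)$. In Sections 4--6 we suppose that $T^*<\infty$ and that $\nu,\beta\ge1$. We fix $T<T^*$ and put
\[
M=2+\sup_{0\le t\le T}\|\rho(t)\|_\infty,\qquad K(t)=2+\|\theta(t)\|_\infty.
\]

We use the following conventions. Unless they are called absolute, positive constants $C,c$ may depend on the data, on $T^*$ and on all parameters in \eqref{param}, but not on $t$, $T$, $M$ or $K$. The letter $n$ denotes an \emph{absolute} exponent, which may change from line to line. We write $A\lesssim B$ if
\[
A\le C_\varepsilon M^{n_\varepsilon}K^\varepsilon B\quad\text{for every }\varepsilon>0,
\]
where $n_\varepsilon$ depends only on $\varepsilon$. If $A\lesssim A^a+B$ with an absolute $a<1$, then $A\lesssim1+B$.

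\section{Energy estimates}
We begin with the conservation laws and a lower bound for the temperature.

\begin{prop}\label{P-en}
There is a constant $\theta_*>0$, independent of $T$ and $M$, such that on $[0,T]$
\begin{equation}\label{en}
\int\rho=\int\rho_0,\qquad \int\rho\big(|u|^2+\theta\big)\le C,\qquad \theta\ge\theta_*.
\end{equation}
\end{prop}

\begin{proof}
The first two statements are conservation of mass and energy. Next,
\[
\lambda\ge(\nu\mu)^{1-1/\beta}\eta^{1/\beta}=c\rho\,\theta^{\frac12-\frac1{2\beta}}.
\]
Wherever $\theta\le1$, it follows that $Q-Pd\ge-P^2/(4\lambda)\ge-C\rho\theta$. The minimum principle for $\eqref{NS2}_3$ gives $\theta\ge\min\{1,\min\theta_0\}e^{-CT^*}$.
\end{proof}

We use $\mu\ge c$ from now on without comment. Conservation of mass and the Sobolev--Poincar\'e inequality give
\begin{equation}\label{poin}
\|f\|_6\le CM^n\big(\|\nabla f\|_2+\|\sqrt\rho f\|_2\big).
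\end{equation}
Since $\lambda\ge\mu$, we also have
\begin{equation}\label{Pd}
|Pd|\le\tfrac12Q+P^2/\mu .
\end{equation}

Next we estimate the dissipation, both in the mean and at each time.

\begin{prop}\label{P-diss}
For $0<\varepsilon\le1/12$ let
\[
\mathcal A_\varepsilon=1+\int\Big(Q+\frac{P^2}\mu+\frac{|\nabla\theta|^2}{\theta^{1+\varepsilon}}\Big)+\|\theta^{1-\varepsilon}\|_3 .
\]
Then $\int_0^T\mathcal A_\varepsilon\,dt\le C_\varepsilon M^n$ and $\mathcal A_\varepsilon\le C_\varepsilon M^nX^{1/2}$. In particular,
\begin{equation}\label{low}
\int\Big(Q+\frac{P^2}\mu+\frac{|\nabla\theta|^2}\theta\Big)+\|\theta\|_3\lesssim X^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $J=\int\theta^{-1-\varepsilon}|\nabla\theta|^2$. Inequality \eqref{poin} with $f=\theta^{(1-\varepsilon)/2}$ gives $\|\theta^{1-\varepsilon}\|_3\le CM^n(1+J)$. Put $a=1/(4-6\varepsilon)$, so that $3a\le6/7$. By H\"older's inequality,
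\[
\int\frac{P^2}\mu\le CM\int\rho\theta^{3/2}\le CM\Big(\int\rho\theta\Big)^{1-a}\Big(\int\rho\theta^{3-3\varepsilon}\Big)^a\le CM^n(1+J)^{6/7}.
\]
Multiply $\eqref{NS2}_3$ by $\theta^{-\varepsilon}$ and $\eqref{NS2}_2$ by $u$. With \eqref{Pd} we obtain
\[
\kappa\varepsilon J\le c_v\int\rho\theta^{-\varepsilon}\dot\theta+C\int\frac{P^2}\mu,\qquad
\frac12\int Q\le-\int\rho u\cdot\dot u+\int\frac{P^2}\mu .
\]
Young's inequality absorbs the last term of the first inequality, at the cost of $C_\varepsilon M^n$. By \eqref{en}, the integrals $\int\rho\theta^{-\varepsilon}\dot\theta$ and $\int\rho u\cdot\dot u$ are time derivatives of bounded functions. Their absolute values are also at most $CX^{1/2}$. Both assertions follow.
\end{proof}

The last estimate of this section uses the function introduced by Vaigant and Kazhikhov \cite{VK}.

\begin{prop}\label{P-eta}
We have
\begin{equation}\label{eta}
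\sup_{0\le t\le T}\|\eta\|_{5/3}\le CM^n.
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi=\Delta^{-1}\dv(\rho u)$, $\St_1=\St-\eta d\,\I$ and $\sigma=\eta/\beta+\varphi$. Apply $\Delta^{-1}\dv$ to the momentum equation and use $\dot\eta=-\beta\eta d$. This gives
\[
\dot\sigma=u\cdot\nabla\varphi-\Delta^{-1}\dv\dv(\rho u\otimes u-\St_1)-\int\eta d .
\]
Write $\mathcal A=\mathcal A_{1/12}$, and let $Y$ be the left side of \eqref{eta}. Korn's inequality and \eqref{poin} give $\|u\|_6^2\le CM^n\mathcal A$. Moreover,
\[
\|\St_1\|_{5/3}\le C\|\sqrt\mu\|_{10}\,\mathcal A^{1/2}\le C\mathcal A,\qquad \Big|\int\eta d\Big|\le Y^{1/2}\mathcal A^{1/2}.
\]
By the Calder\'on--Zygmund inequality and Proposition \ref{P-diss}, $\int_0^T\|\dot\sigma\|_{5/3}\,dt\le CM^n(1+Y^{1/2})$. Since $\frac d{dt}\int\rho\sigma_+^{5/3}=\frac53\int\rho\sigma_+^{2/3}\dot\sigma$, we deduce
\[
\sup_{0\le t\le T}\|\rho^{3/5}\sigma_+\|_{5/3}\le CM^n(1+Y^{1/2}).
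\]
Now $\eta\le\lambda_0$ where $\rho\le1$, and $\eta\le\beta(\rho^{3/5}\sigma_++|\varphi|)$ elsewhere. Also $\|\varphi\|_2\le CM^{1/2}$. Hence $Y\le CM^n(1+Y^{1/2})$, which implies \eqref{eta}.
\end{proof}

\section{Upper and positive lower bounds for the density}
In Sections 5.1 and 5.2 the time is fixed. Balls are taken in $\mathbb R^3$, and functions are extended periodically.

\subsection{Local $L^4$ bounds for the stress}
Define
\[
G=\rho|\dot u|+\frac{c_v\rho|\dot\theta|+P^2/\mu}{2\kappa\mu}+\mu+\mu^2 .
\]
By \eqref{low},
\begin{equation}\label{G2}
G\lesssim\rho|\dot u|+\rho\mu|\psi|+\theta,\qquad \|G\|_2\lesssim X^{1/2}.
\end{equation}
Equation $\eqref{NS2}_3$, inequality \eqref{Pd} and the concavity of $\theta^{a/2}$ give
\begin{equation}\label{super}
|\kappa\Delta\theta+Q|\le\tfrac12Q+2\kappa\mu G,\qquad -\Delta(\mu^a)\ge-a\mu^{a-1}G\quad(0<a\le2).
\end{equation}

\begin{defi}
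Let $\delta\in(0,1/100]$ be the absolute constant fixed in the proof of Proposition \ref{P-local}. For a ball $B$ of radius $r$ put
\[
\mu_B=\inf_B\mu,\qquad h_B=\frac{\mu_B}{r^2},\qquad \lambda_B=(\lambda)_B,\qquad F_B=(F)_B,\qquad q_B=h_B+\Big(Q+\frac{P^2}\mu\Big)_B .
\]
We call $B$ \emph{admissible} if $r^2[G]_{7/4,B}\le\delta\mu_B$.
\end{defi}

The quantity $r^2[G]_{7/4,B}$ is a constant multiple of $r^{2/7}\|G\|_{L^{7/4}(B)}$. Hence every ball contained in an admissible ball is admissible. Since $G\ge\mu+\mu^2$, an admissible ball satisfies $r\le1/10$ and $r^2\mu_B\le1$. Note also that $\mu_B\le\lambda_B$.

\begin{lema}\label{L-weight}
Let $B$ have radius $r$, and let $100B$ be admissible. The constants in {\rm(i)} and {\rm(ii)} are absolute and independent of $\delta$.
\begin{enumerate}
\item[\rm(i)] We have $c\mu_B\le\inf_{16B}\mu\le[\mu]_{5/2,16B}\le C\mu_B$. For $0\le a\le2$, the function $\mu^a$ is comparable on $4B$ to an $A_1$ weight on $\mathbb R^3$ with $A_1$ constant at most $C$.
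\item[\rm(ii)] There is $m\in\bigcap_{p<\infty}W^{2,p}(4B)$ such that
\[
\mu\le m\le(1+C\delta)\mu,\qquad -\Delta m\ge\frac{|\nabla m|^2}{5m}\qquad\text{in }4B.
\]
\item[\rm(iii)] We have $(Q+P^2/\mu)_{8B}\le C\mu_Bh_B$ and $(P^4/\mu^2)_{4B}\lesssim\mu_B^2h_B^2$.
\end{enumerate}
\end{lema}

\begin{proof}
(i) By \eqref{super} with $a=1$ and Lemma \ref{A-harnack}, $[\mu]_{5/2,\tilde B}\le C\inf_{\tilde B}\mu$ whenever $4\tilde B\subset100B$. The choice $\tilde B=16B$ gives the first claim. Let $\mathcal M$ be the centered maximal operator and put $\hat\mu=\big(\mathcal M(\mu^{5/2}1_{4B})\big)^{2/5}$. At points of $4B$ only radii up to $8r$ matter, so $\mu\le\hat\mu\le C\mu$ there. By Lemma \ref{A-weights}(i), $\hat\mu^a$ is an $A_1$ weight.

(ii) Let $\zeta$ be the Newtonian potential of $\frac65\mu^{1/5}G1_{4B}$. Since $\frac2{25}+\frac47<\frac23$, H\"older's inequality and (i) give
\[
0\le\zeta\le Cr^2[\mu]_{5/2,4B}^{1/5}[G]_{7/4,4B}\le C\delta\inf_{4B}\mu^{6/5}.
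\]
By \eqref{super}, $\mu^{6/5}+\zeta$ is superharmonic in $4B$. Then $m=(\mu^{6/5}+\zeta)^{5/6}$ has both properties.

(iii) By (i), $(\theta)_{16B}\le C\mu_B^2$ and $(\mu G)_{16B}\le C\mu_Bh_B$. Test $\frac12Q\le-\kappa\Delta\theta+2\kappa\mu G$ with a cutoff supported in $16B$, and use $P^2/\mu\le2\kappa\mu G$. This gives the first bound. By \eqref{super} it also gives $(|\Delta\theta|)_{8B}\le C\mu_Bh_B$. The interior estimate for the Laplacian with $L^1$ data yields
\[
[\theta]_{3-\varepsilon,4B}\le C_\varepsilon\big((\theta)_{8B}+r^2(|\Delta\theta|)_{8B}\big)\le C_\varepsilon\mu_B^2 .
\]
Therefore $(P^4/\mu^2)_{4B}\lesssim(\theta^3)_{4B}\lesssim\mu_B^6\le\mu_B^2h_B^2$, where we used $r^2\mu_B\le1$.
\end{proof}

We can now prove the basic elliptic estimate. It is essential that the right side of \eqref{loc4} contains only the first power of $\lambda_B$.

\begin{prop}\label{P-local}
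There are absolute constants $\delta$ and $\nu_0$ such that the following holds for $\nu\ge\nu_0$. Let $100B$ be admissible and put $\Sigma_B=\mu|D|+|F-F_B|+P$. Then
\begin{gather}
(\Sigma_B^2/\mu)_B\le Cq_B,\qquad q_B\le C\mu_Bh_B,\qquad |F_B|+(|\St|)_B\le C(\lambda_Bq_B)^{1/2},\label{loc2}\\
(\Sigma_B^4/\mu^2)_B\lesssim\lambda_B\mu_Bh_B^2.\label{loc4}
\end{gather}
\end{prop}

\begin{proof}
By Lemma \ref{L-weight}(i), the weighted inequalities of Lemma \ref{A-weights} hold with absolute constants on all balls contained in $4B$, for the weights $\mu^a$, $0\le a\le2$.

\medskip\noindent\textbf{Step 1: The $L^2$ bounds.}
Let $r$ be the radius of $B$. Put $H_0=\nabla\Delta^{-1}(\rho\dot u1_{4B})$, with the inverse Laplacian of $\mathbb R^3$, and $H=H_0+P\I$. Then
\begin{equation}\label{ell}
\dv(2\mu D+F\I)=\dv H\quad\text{in }4B.
\end{equation}
The Hardy--Littlewood--Sobolev inequality gives $[H_0]_{4,4B}\le Cr[G]_{7/4,4B}\le C\mu_B/r$. With Lemma \ref{L-weight} we obtain
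\begin{equation}\label{H}
[H_0/\sqrt\mu]_{4,4B}^2\le Ch_B,\qquad [H/\sqrt\mu]_{4,4B}^4\lesssim\mu_B^2h_B^2 .
\end{equation}
The first inequality in \eqref{loc2} follows from \eqref{ell}, \eqref{H} and the pressure estimate, Lemma \ref{A-weights}(iv), on $B$. The second follows from Lemma \ref{L-weight}(iii). The third follows from $F^2+|\St|^2\le C\lambda(Q+P^2/\mu)$.

Define
\[
\cF=\sqrt\mu|D|+\frac{|F-F_B|}{\sqrt\mu},\qquad f=\frac{|H|}{\sqrt\mu}+\sqrt\mu\,|d|\,1_{\{|F|\le2|F_B|\}}.
\]
The pressure estimate on $4B$ controls $F-(F)_{4B}$, and hence also $F_B-(F)_{4B}$. It gives the first of the bounds
\begin{equation}\label{Ff}
[\cF]_{2,4B}^2\le C\mu_Bh_B,\qquad [f]_{4,4B}^4\lesssim\lambda_B\mu_Bh_B^2 .
\end{equation}
For the second, note that where $|F|\le2|F_B|$ we have
\[
\mu^2d^4\le QF^2/\mu\le CQF_B^2/\mu_B\le CQ\lambda_Bh_B,
\]
and use \eqref{H} and Lemma \ref{L-weight}(iii). Where $|F|>2|F_B|$, we have $\nu\mu|d|\le|F|\le2|F-F_B|$. Thus
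\begin{equation}\label{dsmall}
\sqrt\mu\,|d|\le f+2\nu^{-1}\cF\quad\text{in }4B.
\end{equation}

\medskip\noindent\textbf{Step 2: Comparison with a Stokes flow.}
All constants in Steps 2 and 3 are absolute. Let $\tilde B$ be a ball with $4\tilde B\subset4B$, and let $m$ be as in Lemma \ref{L-weight}. Let $w\in u+H^1_0(4\tilde B)$ and $\pi\in L^2(4\tilde B)$ solve
\[
\dv(2m\D w+\pi\I)=0,\qquad \dv w=(d)_{4\tilde B},\qquad (\pi)_{4\tilde B}=(F)_{4\tilde B}.
\]
The difference $e=u-w$ satisfies
\[
\dv\big(2m\D e+(F-\pi)\I\big)=\dv\big(H+2(m-\mu)D\big),\qquad \dv e=d-(d)_{4\tilde B}.
\]
Lemma \ref{A-weights}(iii) provides $v\in H_0^1(4\tilde B)$ with $\dv v=\dv e$ and $[\sqrt\mu\nabla v]_{2,4\tilde B}\le C[\sqrt\mu\,d]_{2,4\tilde B}$. Test the equation with $e-v$ and use the weighted Korn inequality, noting that $\A(e-v)$ has mean zero. Then apply the pressure estimate. By \eqref{dsmall}, the function $\cF_1=\sqrt\mu|\D e|+|F-\pi|/\sqrt\mu$ satisfies
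\begin{equation}\label{F1}
[\cF_1]_{2,4\tilde B}\le C[f]_{2,4\tilde B}+C(\delta+\nu^{-1})[\cF]_{2,4\tilde B}.
\end{equation}

\medskip\noindent\textbf{Step 3: A reverse H\"older inequality.}
By interior regularity, $w\in H^2_{\rm loc}$ and $\pi\in H^1_{\rm loc}$. Subtracting a rotation from $w$ does not change $\D w$, so in this step we assume $(\A w)_{4\tilde B}=0$. Let $\chi$ be a standard cutoff for $2\tilde B$ in $4\tilde B$. Differentiate the Stokes system in $x_k$, test with $\chi^2\partial_kw$, and sum over $k$. Since $\nabla\dv w=0$ and $|\nabla\pi|\le C(m|\nabla\D w|+|\nabla m||\D w|)$, we find
\[
\int_{4\tilde B}\chi^2\big(2m|\nabla\D w|^2+\nabla m\cdot\nabla|\D w|^2\big)\le C\int_{4\tilde B}\chi|\nabla\chi||\nabla w|\big(m|\nabla\D w|+|\nabla m||\D w|\big).
\]
Integrate the second term on the left by parts and use the lower bound for $-\Delta m$. Young's inequality gives
\[
\int_{4\tilde B}\chi^2\Big(m|\nabla\D w|^2+\frac{|\nabla m|^2}m|\D w|^2\Big)\le C\int_{4\tilde B}|\nabla\chi|^2m|\nabla w|^2 .
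\]
By Sobolev's inequality for $\chi\sqrt m\,\D w$ and the weighted Korn inequality,
\[
[\sqrt\mu\,\D w]_{6,2\tilde B}\le C[\sqrt\mu\,\D w]_{2,4\tilde B}.
\]
The pressure estimate gives the same bound for $[(\pi-(\pi)_{2\tilde B})/\sqrt\mu]_{6,2\tilde B}$. Furthermore,
\[
|(\pi)_{2\tilde B}-F_B|\le[(\pi-F_B)/\sqrt\mu]_{2,2\tilde B}\,(\mu)_{2\tilde B}^{1/2},\qquad (\mu)_{2\tilde B}\le C\inf_{2\tilde B}\mu .
\]
Put $\cF_2=\sqrt\mu|\D w|+|\pi-F_B|/\sqrt\mu$. Since $\cF_2\le\cF+\cF_1$, we have proved
\begin{equation}\label{F2}
[\cF_2]_{6,2\tilde B}\le C[\cF_2]_{2,4\tilde B}\le C\big([\cF]_{2,4\tilde B}+[f]_{2,4\tilde B}\big).
\end{equation}

\medskip\noindent\textbf{Step 4: Conclusion.}
We have $\cF\le\cF_1+\cF_2$. By \eqref{F1} and \eqref{F2}, Lemma \ref{A-shen} applies once $\delta+\nu^{-1}$ is below an absolute constant. This fixes $\delta$ and $\nu_0$. We obtain $[\cF]_{4,B}\le C([\cF]_{2,4B}+[f]_{4,4B})$. Now \eqref{loc4} follows from \eqref{Ff} and Lemma \ref{L-weight}(iii).
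\end{proof}

From now on $\nu\ge\nu_0$.

\subsection{Global bounds for the stress}
Let $100\,r(x)$ be the largest radius of an admissible ball centered at $x$. It is positive, and for this ball equality holds in the definition of admissibility. Since admissibility passes to smaller balls, $r$ is Lipschitz with constant $1/100$.

Choose a maximal disjoint family of balls $B(x_j,r_j/20)$ in $\T^3$, where $r_j=r(x_j)$. It is finite. Put $B_j=B(x_j,r_j)$ and $B_j'=\frac14B_j$. The Lipschitz bound has the following consequences. The balls $\frac18B_j$ cover $\T^3$, and the balls $B_j$ have bounded overlap. If $B_i'$ meets $B_j'$, then $r_i$ is comparable to $r_j$ and $B_i'\subset B_j$. In that case $\mu_{B_i}$ and $\mu_{B_j}$ are comparable, by Lemma \ref{L-weight}(i). Fix a partition of unity $0\le\chi_j\in C_c^\infty(B_j')$ with $|\nabla^k\chi_j|\le Cr_j^{-k}$ for $k\le2$.

We write $\mu_j,h_j,\lambda_j,F_j,q_j,\Sigma_j$ for the quantities attached to $B_j$, and we set
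\[
\eta_j=(\eta)_{B_j},\qquad a_j=h_j+|(\A u)_{B_j'}|^2,\qquad \|h\|_{\ell^p}=\Big(\sum_j|B_j|\,h_j^p\Big)^{1/p},
\]
with the same norms for other sequences. By Lemma \ref{L-weight}(i) and \eqref{eta},
\begin{equation}\label{lam}
\lambda_j\le C\mu_j+\eta_j,\qquad \|(\eta_j)\|_{\ell^{5/3}}\lesssim1,\qquad \eta_j\lesssim r_j^{-9/5}.
\end{equation}

For a smooth vector field $v$ define
\[
\mathcal R_jv=(v)_{B_j'}+(\A v)_{B_j'}(x-x_j),\qquad \bar v=\sum_j\chi_j\mathcal R_jv .
\]
On $B_j'$ we have $\bar v-\mathcal R_jv=\sum_i\chi_i\mathcal R_i(v-\mathcal R_jv)$, where only balls $B_i'\subset B_j$ occur. The Korn and Sobolev--Poincar\'e inequalities on $B_j$ therefore give
\begin{equation}\label{rigid}
\frac{[v-\bar v]_{6,B_j'}}{r_j}+[\nabla(v-\bar v)]_{2,B_j'}+\sup_{B_j'}\Big(|\nabla\bar v-(\A v)_{B_j'}|+r_j|\nabla^2\bar v|\Big)\le C[\D v]_{2,B_j}.
\end{equation}

The next lemma is the precise sense in which heating controls the velocity gradient.

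\begin{lema}\label{L-seq}
For $2\le p\le6$,
\begin{equation}\label{seq}
\|a\|_{\ell^p}+\|\nabla\bar u\|_{2p}^2\le C\|h\|_{\ell^p}\le C\|G\|_p .
\end{equation}
Moreover,
\begin{equation}\label{S}
\mu_j\lesssim X^{3/8},\qquad r_j^{-1}\lesssim X,\qquad S:=\sum_j|B_j|\lambda_jq_j\lesssim X^{19/20}.
\end{equation}
\end{lema}

\begin{proof}
Apply Lemma \ref{A-harnack} on $100B_j$, and use the equality in the definition of admissibility. This gives
\[
\mu_j\le C[\mu]_{5/2,100B_j}\le Cr_j^2[G]_{7/4,400B_j}.
\]
Hence $h_j\le C\big(\mathcal M(G^{7/4})\big)^{4/7}$ on $B_j$, and the maximal theorem gives $\|h\|_{\ell^p}\le C\|G\|_p$.

By \eqref{loc2}, $[D]_{2,B_j}^2\le Ch_j$. Then \eqref{rigid} shows that $|\D\bar u|^2\le Ch_j$ and $a_j\le C(h_j+|\nabla\bar u|^2)$ on $B_j'$. Korn's inequality in $L^{2p}(\T^3)$ completes the proof of \eqref{seq}.

By \eqref{G2} and \eqref{low},
\[
\mu_j^2/r_j\le C\|h\|_{\ell^2}^2\lesssim X,\qquad \mu_j^2r_j\le C\|\theta\|_3\lesssim X^{1/2}.
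\]
These imply the first two bounds in \eqref{S}. Finally, $\sum|B_j|q_j\lesssim X^{1/2}$ by \eqref{low} and \eqref{seq}. Also $\sum|B_j|q_jr_j^{-2}\le C\|h\|_{\ell^2}^2\lesssim X$ by \eqref{loc2}. From \eqref{lam} and H\"older's inequality we conclude that $S\lesssim X^{3/8}X^{1/2}+X^{9/10}X^{1/20}$.
\end{proof}

\begin{prop}\label{P-global}
For every $j$,
\begin{equation}\label{quart}
(\Sigma^2|U|^2)_{B_j'}\lesssim\lambda_j\mu_ja_j^2 .
\end{equation}
Furthermore,
\begin{equation}\label{cubic}
\int|\St||U|^2\lesssim X^{39/40},\qquad \|\Sigma U\|_2+\|\theta\|_{H^2}\lesssim X^2,\qquad K\le CM^nX^3.
\end{equation}
\end{prop}

\begin{proof}
Korn's inequality gives $(|U|^2)_{B_j'}\le Ca_j$. The Korn inequality in $L^4$ with weight $\mu^2$, together with \eqref{loc4} and $(\mu^2)_{B_j}\le C\mu_j^2$, gives $(\mu^2|U|^4)_{B_j'}\lesssim\lambda_j\mu_ja_j^2$. Since
\[
\Sigma^2|U|^2\le C\big(\mu^2|U|^4+\Sigma_j^4/\mu^2+F_j^2|U|^2\big),
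\]
estimate \eqref{quart} follows from Proposition \ref{P-local}. Similarly,
\[
(|\St||U|^2)_{B_j'}\le C|F_j|a_j+C(\Sigma_j^2/\mu)_{B_j'}^{1/2}(\mu|U|^4)_{B_j'}^{1/2}\lesssim(\lambda_jq_j)^{1/2}a_j .
\]
Summation gives $\int|\St||U|^2\lesssim S^{1/2}\|a\|_{\ell^2}\lesssim X^{39/40}$.

By \eqref{lam} and \eqref{S}, $\lambda_j\mu_j\lesssim X^3$. Hence $\|\Sigma U\|_2^2\lesssim X^4$. The temperature equation now yields
\[
K\le C\|\theta\|_{H^2}\le C\big(\|\theta\|_1+\|\Sigma U\|_2+\|\rho\dot\theta\|_2\big)\lesssim X^2+K^{1/2}X^{1/2}.
\]
Thus $K\lesssim X^2$ and $\|\theta\|_{H^2}\lesssim X^2$. Taking $\varepsilon=1/3$ in $K\lesssim X^2$ gives the last bound.
\end{proof}

\subsection{Bounds for the material derivatives}
Define
\begin{equation}\label{Phi}
L=L(\psi)=10+\log(1+\psi^2),\qquad \Phi(\psi)=\frac{\psi^2}8\Big(1-\frac1L\Big).
\end{equation}
We use the functional
\[
\cL=\int\Big(\frac12\rho|\dot u|^2+c_v\rho\theta\Phi(\psi)+\St:U^2\Big)
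\]
and the two dissipation rates
\begin{align*}
\cD&=\int\big(2\mu|\dot D|^2+\lambda\dot d^2+\theta|\nabla\psi|^2+Q\psi^2\big),\\
\cD_*&=\int\big(2\mu|\dot D|^2+\lambda\dot d^2+\theta|\nabla\psi|^2+Q\psi^2L^{-2}\big).
\end{align*}
The errors are measured by
\[
E=\frac{\Sigma|U|+P|\psi|}{\sqrt\mu},\qquad \cE=\int E^2,\qquad \mathcal I=\int\St:(\nabla\dot u\,U).
\]
We compare all quantities with the number $N\ge1$ defined by
\begin{equation}\label{N}
N^3=X^{3/2}+\cD+\cE .
\end{equation}
The identity $\nabla\dot u=\dot U+U^2$ and the temperature equation give
\begin{equation}\label{easy}
\int\mu|\D\dot u|^2\le CN^3,\qquad |\Delta\theta|\le C\sqrt\mu\,E .
\end{equation}

\begin{lema}\label{L-ineq}
We have
\begin{equation}\label{ineq}
\frac d{dt}\cL+c\cD_*\le C\Big(\int Q+\cE+\cE^{1/2}\cD^{1/2}\Big)+3|\mathcal I| .
\end{equation}
\end{lema}

\begin{proof}
On symmetric matrices define the nonnegative bilinear forms
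\[
\cQ_1(A,B)=\mu(2A:B+\nu\tr A\tr B),\qquad \cQ_2(A,B)=\eta\tr A\tr B,
\]
and put $Q_i=\cQ_i(D,D)$. Then $Q=Q_1+Q_2$. Since $\dot\mu=\frac12\psi\mu$, $\dot\eta=-\beta\eta d$ and $\dot P=P(\psi-d)$,
\begin{align*}
\dot\St:\dot D&=(\cQ_1+\cQ_2)(\dot D,\dot D)+\tfrac12\psi\cQ_1(D,\dot D)-\beta\eta d^2\dot d-P(\psi-d)\dot d,\\
\dot Q&=2(\cQ_1+\cQ_2)(D,\dot D)+\tfrac12\psi Q_1-\beta\eta d^3 .
\end{align*}
Insert these formulas in the two identities of Lemma \ref{A-id} and add. The result is
\begin{equation}\label{sum}
\frac d{dt}\cL+\int\big(\kappa\Phi''\theta|\nabla\psi|^2+Z_1+Z_2\big)=3\mathcal I+\kappa\int\Phi''\nabla\psi\cdot(2D-d\I)\nabla\theta+\int Z_3,
\end{equation}
where
\begin{align*}
Z_1&=\cQ_1(\dot D,\dot D)+\big(\tfrac12\psi-2\Phi'\big)\cQ_1(D,\dot D)+\big(\tfrac12\psi\Phi'-\Phi\big)Q_1,\\
Z_2&=\cQ_2(\dot D,\dot D)-2\Phi'\cQ_2(D,\dot D)+(\psi\Phi'-\Phi)Q_2,\\
Z_3&=\beta\eta d^2\dot d+P(\psi-d)\dot d-d\,\St:\dot D+\St:\big(U\,\D\dot u-\D\dot u\,U-2U^3\big)\\
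&\quad+\Phi'\big(dQ-\beta\eta d^3-P\dot d\big)-\Phi Pd .
\end{align*}

Put $\tau=\psi^2/(1+\psi^2)$. Then $\Phi'=\frac\psi4(1-L^{-1}+\tau L^{-2})$ and $\frac15\le\Phi''\le\frac13$. Consequently,
\[
\Big|\frac\psi2-2\Phi'\Big|\le\frac{|\psi|}{2L},\qquad \frac12\psi\Phi'-\Phi=\frac{\tau\psi^2}{8L^2}\ge\frac{\psi^2}{8L^2}-1,
\]
\[
|2\Phi'|\le\frac{|\psi|}2,\qquad \psi\Phi'-\Phi\ge\frac{9\psi^2}{80}.
\]
The Cauchy--Schwarz inequality for $\cQ_i$ and the inequality $\frac12xy\le\frac34x^2+\frac1{12}y^2$ give
\[
Z_1\ge\frac14\cQ_1(\dot D,\dot D)+\frac{Q_1\psi^2}{24L^2}-Q_1,\qquad Z_2\ge\frac14\cQ_2(\dot D,\dot D)+\frac7{240}Q_2\psi^2 .
\]
Next, $\eta|d|+|\St|\le C\Sigma$, $Q\le C\Sigma|U|$ and $\mu d^2\le Q$. Term by term, these imply
\[
|Z_3|\le CE\big(E+\sqrt\mu|\dot D|+\sqrt Q\,|\psi|\big).
\]
Finally, by Lemma \ref{A-grad} and \eqref{easy},
\[
\int\frac{|U|^2|\nabla\theta|^2}\theta\le\Big(\int\mu|U|^4\Big)^{1/2}\Big(\int\frac{|\nabla\theta|^4}{\theta^{5/2}}\Big)^{1/2}\le C\cE .
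\]
So the middle term on the right of \eqref{sum} is at most $C\cE^{1/2}\cD^{1/2}$. This proves \eqref{ineq}.
\end{proof}

We now show that the errors are of lower order than $N^3$, while the dissipation is essentially of order $N^3$.

\begin{lema}\label{L-err}
We have
\begin{equation}\label{err}
\cE+\sum_j|B_j|\lambda_ja_j^2\lesssim N^{29/10},\qquad N^3\lesssim(1+\cD_*)\log^2(2+N).
\end{equation}
\end{lema}

\begin{proof}
\textbf{Step 1: An $L^6$ bound.} We claim that
\begin{equation}\label{G6}
\|\mu\psi\|_6+\|G\|_6\lesssim N^{3/2}.
\end{equation}
The function $\phi=\psi_+^2-(\theta_*/\theta)^\varepsilon\psi^2$ satisfies $\dot\theta\phi\ge0$. Testing $\eqref{NS2}_3$ with $\phi$ and using \eqref{Pd}, we get
\[
\int\frac{\psi^2|\nabla\theta|^2}{\theta^{1+\varepsilon}}\le C_\varepsilon\int|\psi||\nabla\theta||\nabla\psi|+C_\varepsilon\int\Big(Q+\frac{P^2}\mu\Big)\psi^2 .
\]
Hence $Y=\int\psi^2|\nabla\theta|^2/\theta$ satisfies $Y\lesssim Y^{1/2}N^{3/2}+N^3$. It follows that $\|\nabla(\mu\psi)\|_2^2\lesssim N^3$. By \eqref{poin}, \eqref{easy} and Korn's inequality, $\|\mu\psi\|_6+\|\dot u\|_6\lesssim N^{3/2}$.

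By \eqref{low} and \eqref{easy}, $K\le C(\|\theta\|_1+\|\Delta\theta\|_2)\lesssim N+K^{1/4}N^{3/2}$. Thus $K\lesssim N^2$ and $\|\theta\|_6^2\le K\|\theta\|_3\lesssim N^3$. In view of \eqref{G2}, this proves \eqref{G6}.

\medskip\noindent\textbf{Step 2: The errors.}
Interpolation between \eqref{G2} and \eqref{G6} gives $\|G\|_{12/5}\lesssim N^{9/8}$ and $\|G\|_5\lesssim N^{29/20}$. By \eqref{lam} and Lemma \ref{L-seq},
\[
\sum_j|B_j|\lambda_ja_j^2\lesssim N^{3/4}\|a\|_{\ell^2}^2+\|a\|_{\ell^5}^2\lesssim N^{29/10}.
\]
By \eqref{quart}, the same bound holds for $\int\Sigma^2|U|^2/\mu$. The other part of $\cE$ satisfies
\[
\int\frac{P^2\psi^2}\mu\le C\int\mu G^2\le C\|\mu\|_6\|G\|_{12/5}^2\lesssim N^{11/4}.
\]

\medskip\noindent\textbf{Step 3: The dissipation.}
Test $\eqref{NS2}_2$ with $\dot u$ and $\eqref{NS2}_3$ with $\psi$:
\[
\int\rho|\dot u|^2=-\int\St:(\dot D+U^2),\qquad c_v\int\rho\theta\psi^2=-\kappa\int\nabla\theta\cdot\nabla\psi+\int(Q-Pd)\psi .
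\]
The Cauchy--Schwarz inequality, \eqref{low} and \eqref{cubic} give $X\lesssim X^{1/4}\cD^{1/2}+X^{39/40}$. Hence $X^{3/2}\lesssim1+\cD$. By \eqref{N} and Step 2, it follows that $N^3\lesssim1+\cD$.

It remains to compare $\cD$ with $\cD_*$. Where $|\psi|\le N^9$, we have $L\le C\log(2+N)$. On the rest of the torus, \eqref{cubic} and \eqref{G6} give
\[
\int_{\{|\psi|>N^9\}}Q\psi^2\le N^{-9}\|Q\|_2\|\psi\|_6^3\lesssim N^{-9+4+9/2}\le1 .
\]
This proves the second bound in \eqref{err}.
\end{proof}

The integral $\mathcal I$ contains the skew part of $\nabla\dot u$, which the dissipation does not control with the weight $\mu$. We estimate it by using the momentum equation once more.

\begin{lema}\label{L-I}
We have $|\mathcal I|\lesssim N^{239/80}$.
\end{lema}

\begin{proof}
Put $\xi=\dot u$, $e_j=[\D\xi]_{2,B_j}$ and $g_j=[\nabla\xi]_{2,B_j}$. By \eqref{easy} and Korn's inequality,
\begin{equation}\label{eg}
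\sum_j|B_j|\big(\mu_je_j^2+g_j^2\big)\le CN^3 .
\end{equation}
By \eqref{rigid}, on $B_j'$ we have $|\nabla\bar\xi|\le Cg_j$ and $|\dv\bar\xi|+r_j|\nabla^2\bar\xi|\le Ce_j$.

Let $v$ be the mollification of $\bar u$ at the scale $l=N^{-1/20}$, and let $w=u-v$. By \eqref{seq}, $\|\nabla\bar u\|_4\lesssim N^{1/2}$. By \eqref{rigid} and \eqref{S}, $[u-\bar u]_{6,B_j'}\le Cr_jh_j^{1/2}=C\mu_j^{1/2}\lesssim N^{3/8}$. With Morrey's inequality we obtain
\begin{equation}\label{vw}
\|\nabla v\|_\infty\lesssim l^{-3/4}N^{1/2}=N^{43/80},\qquad [w]_{6,B_j'}\lesssim N^{3/8}+l^{1/4}N^{1/2}\lesssim N^{39/80}.
\end{equation}
We split
\[
\mathcal I=\int\St:\big(\nabla(\xi-\bar\xi)\,U\big)+\int\St:(\nabla\bar\xi\,\nabla v)+\int\St:(\nabla\bar\xi\,\nabla w)=:I_1+I_2+I_3 .
\]

For $I_1$, we use \eqref{rigid}, \eqref{quart}, \eqref{err} and \eqref{eg}:
\begin{equation}\label{I1}
|I_1|\lesssim\sum_j|B_j|(\lambda_j\mu_j)^{1/2}a_je_j\lesssim N^{29/20}N^{3/2}=N^{236/80}.
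\end{equation}

For $I_2$, we use \eqref{loc2}, \eqref{S}, \eqref{eg} and \eqref{vw}:
\begin{equation}\label{I2}
|I_2|\le C\|\nabla v\|_\infty S^{1/2}N^{3/2}\lesssim N^{43/80}N^{19/20}N^{3/2}=N^{239/80}.
\end{equation}

For $I_3$, let $\bar F=\sum_j\chi_jF_j$. We move the derivative off $w$ and use $\dv\St=\rho\dot u$. In the term containing $\bar F$ we integrate by parts once more. This gives
\begin{equation}\label{I3}
\begin{split}
I_3={}&-\int\rho\dot u\cdot(w\cdot\nabla)\bar\xi-\int(\St-\bar F\I):(w\cdot\nabla)\nabla\bar\xi+\int(w\cdot\nabla\bar F)\dv\bar\xi\\
&+\int\bar Fd\dv\bar\xi-\int\bar F\dv v\dv\bar\xi .
\end{split}
\end{equation}
By \eqref{loc2} and Lemma \ref{L-weight}(i),
\[
[\Sigma_j]_{6/5,B_j}\le[\Sigma_j/\sqrt\mu]_{2,B_j}[\sqrt\mu]_{3,B_j}\le C\mu_jh_j^{1/2}=Cr_j\mu_j^{1/2}h_j .
\]
If $B_i'$ meets $B_j'$, we average $|F-F_i|+|F-F_j|$ over $B_i'$ and find the same bound for $|F_i-F_j|$. Therefore
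\[
r_j^{-1}[\St-\bar F\I]_{6/5,B_j'}+\sup_{B_j'}|\nabla\bar F|\le C\mu_j^{1/2}h_j,\qquad \sup_{B_j'}|\bar F|\le C(\lambda_j\mu_jh_j)^{1/2}.
\]
Also $[\rho\dot u]_{7/4,B_j}\le h_j$, since $B_j$ is admissible. By \eqref{vw}, the first three terms of \eqref{I3} are
\[
\lesssim N^{39/80}\sum_j|B_j|\,h_j\big(g_j+\mu_j^{1/2}e_j\big)\lesssim N^{39/80}\,N\,N^{3/2}=N^{239/80}.
\]
Since $[d]_{2,B_j}\le Ch_j^{1/2}$, the fourth term is bounded as in \eqref{I1}. Since $\|\bar F\|_2\le CS^{1/2}$, the fifth is bounded as in \eqref{I2}.
\end{proof}

\begin{prop}\label{P-X}
We have
\begin{equation}\label{Xbound}
\sup_{0\le t\le T}\big(X+\|\theta\|_{H^2}+\|\nabla u\|_4\big)+\int_0^T\big(\|\dot u\|_6^2+\|\dot\theta\|_6^2\big)\,dt\le CM^n .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{cubic}, $K\le CM^nX^3\le CM^nN^6$. We can therefore remove the factor $K^\varepsilon$ in the symbol $\lesssim$ by fixing a small absolute $\varepsilon$. Estimate \eqref{low} and Lemmas \ref{L-ineq}--\ref{L-I} then give
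\[
\frac d{dt}\cL+c\cD_*\le CM^nN^{3-1/100},\qquad N^{3-1/200}\le CM^n(1+\cD_*).
\]
By Young's inequality,
\[
\frac d{dt}\cL+\frac c2\cD_*\le CM^n .
\]
Similarly, \eqref{cubic} gives $\int|\St||U|^2\le CM^nX^{79/80}$. Since $\Phi(\psi)\ge\frac9{80}\psi^2$, it follows that $\cL\ge cX-CM^n$. The number $\cL(0)$ is determined by the data. Hence
\[
\sup_{0\le t\le T}X+\int_0^T\cD_*\,dt\le CM^n .
\]
Now \eqref{cubic} bounds $K$, $\|\theta\|_{H^2}$ and $\|U\|_4$ by $CM^n$. Finally,
\[
\|\nabla\dot u\|_2^2+\|\nabla\psi\|_2^2\le C\big(\cD_*+\|U\|_4^4\big),\qquad |\dot\theta|\le K|\psi|,
\]
and \eqref{poin} gives the bound for the time integral.
\end{proof}

\subsection{The density bounds}
Let $\omega=\curl u$, and let $\Pi=(2\mu+\lambda)d-P$ be the effective viscous flux.

\begin{prop}\label{P-rho}
There is an absolute constant $\beta_0$ such that, for $\beta\ge\beta_0$,
\begin{equation}\label{rho}
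C^{-1}\le\rho\le C\quad\text{on }\T^3\times[0,T],\qquad \int_0^T\|(\Pi,\mu\omega)\|_{W^{1,4}}^2\,dt\le C.
\end{equation}
\end{prop}

\begin{proof}
The momentum equation and $\dv\omega=0$ give
\[
\nabla\Pi-\curl(\mu\omega)=\rho\dot u-2(U^t-d\I)\nabla\mu,\qquad \dv(\mu\omega)=\omega\cdot\nabla\mu .
\]
Put $Y=\|(\Pi,\mu\omega)\|_{W^{1,4}}$. By \eqref{low}, \eqref{eta} and \eqref{Xbound}, and since $\|F\|_1^2\le\|\lambda\|_1\|Q\|_1$,
\[
\|(\Pi,\mu\omega)\|_1+\|\nabla\mu\|_6+\|P\|_\infty\le CM^n .
\]
Moreover $|d|\le C(|\Pi|+P)$. The div--curl estimate and the embedding $W^{1,4}\subset L^\infty$ therefore yield
\[
\|U\|_{12}\le C\big(\|(\Pi,\mu\omega)\|_{12}+\|P\|_{12}\big)\le CM^n\big(1+Y^{11/12}\big).
\]
By the Helmholtz decomposition in $L^4$,
\[
Y\le CM^n+C\|\rho\dot u\|_4+C\|\nabla\mu\|_6\|U\|_{12}\le CM^n\big(1+\|\dot u\|_6+Y^{11/12}\big).
\]
Young's inequality and \eqref{Xbound} give $\int_0^TY^2\,dt\le CM^n$.

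Along particle paths,
\[
\dot\eta=-\beta\eta\,\frac{\Pi+P}{2\mu+\lambda}\le\beta\|\Pi\|_\infty .
\]
Integrating in time, we obtain $M^\beta\le CM^{n_0}$ with an absolute exponent $n_0\ge0$. Set $\beta_0=n_0+1$. Then $M\le C$, and so $\int_0^TY^2dt\le C$. In particular $\int_0^T\|d\|_\infty dt\le C$, and the lower bound follows from $\eqref{NS2}_1$.
\end{proof}

\section{Higher-order estimates}
From now on $\beta\ge\beta_0$, so the right side of \eqref{Xbound} is a constant. We estimate the density gradient by the logarithmic argument of Huang--Li--Xin \cite{HLX}.

\begin{prop}\label{P-high}
We have
\[
\sup_{0\le t\le T}\big(\|u\|_\infty+\|\nabla\rho\|_4\big)+\int_0^T\big(\|\nabla u\|_\infty^2+\|\nabla\theta\|_\infty^2\big)\,dt\le C.
\]
\end{prop}

\begin{proof}
The bound for $u$ follows from \eqref{poin}, \eqref{Xbound} and $W^{1,4}\subset L^\infty$. The function
\[
A(t)=1+\|(\Pi,\mu\omega)\|_{W^{1,4}}+\|\dot\theta\|_6
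\]
is bounded in $L^2(0,T)$. Since $d=(\Pi+P)/(2\mu+\lambda)$, we have
\[
\|(d,\omega)\|_\infty\le CA,\qquad \|\nabla^2u\|_4\le C\|\nabla(d,\omega)\|_4\le CA\big(1+\|\nabla\rho\|_4\big).
\]
The Beale--Kato--Majda inequality \cite{BKM,HLX} states that
\[
\|\nabla u\|_\infty\le C\|(d,\omega)\|_\infty\log\big(e+\|\nabla^2u\|_4\big)+C\|\nabla u\|_2+C .
\]
Hence $y=e+\|\nabla\rho\|_4$ satisfies
\[
y'\le C\|\nabla u\|_\infty\,y+C\|\nabla d\|_4\le CA^2y\log y .
\]
By Gr\"onwall's inequality, $y\le C$. Then $\|\nabla u\|_\infty\le C\|\nabla u\|_{W^{1,4}}\le CA$. Finally, the temperature equation gives
\[
\|\nabla\theta\|_\infty\le C\|\Delta\theta\|_4\le C\big(\|\dot\theta\|_4+(1+\|\nabla u\|_\infty)\|\nabla u\|_4\big)\le CA. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}
Take $\nu_0$ from Proposition \ref{P-local} and $\beta_0$ from Proposition \ref{P-rho}. By Section 3 there is a unique smooth solution with positive density and temperature on a maximal interval $[0,T^*)$. Suppose that $T^*<\infty$. Propositions \ref{P-en}, \ref{P-X}, \ref{P-rho} and \ref{P-high} bound every quantity in \eqref{crit} on $[0,T]$, with constants independent of $T<T^*$. By Lemma \ref{L-cont} the solution extends beyond $T^*$, a contradiction. Hence $T^*=\infty$. \qed

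\section{Appendix}
\subsection{Tools from elliptic theory and harmonic analysis}
The first tool is a case of the weak Harnack inequality \cite[Theorem 8.18]{GT}.

\begin{lema}\label{A-harnack}
Let $B\subset\mathbb R^3$ have radius $r$. If $z\in H^1(4B)$, $z\ge0$ and $-\Delta z\ge-g$ in $4B$, then, with an absolute constant,
\[
[z]_{5/2,B}\le C\Big(\inf_Bz+r^2[g]_{7/4,4B}\Big).
\]
\end{lema}

A positive function $\varpi$ on $\mathbb R^3$ is an $A_1$ weight with constant $A$ if $(\varpi)_B\le A\operatorname{ess\,inf}_B\varpi$ for all balls $B$. Part (i) below is due to Coifman--Rochberg \cite{CR}. For the Korn inequality (ii) and the divergence equation (iii), see Diening--R\r u\v zi\v cka--Schumacher \cite{DRS}. Weighted and unweighted means can be interchanged in these statements, because averaging over $B$ is bounded on $L^p(B,\varpi\,dx)$.

\begin{lema}\label{A-weights}
\begin{enumerate}
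\item[\rm(i)] If $0\not\equiv g\in L^1(\mathbb R^3)$ and $0\le a\le4/5$, then $(\mathcal Mg)^a$ is an $A_1$ weight with an absolute constant.
\end{enumerate}
Let $\varpi$ be an $A_1$ weight, $B$ a ball and $1<p<\infty$. In the following, $C$ depends only on $p$ and on a bound for the $A_1$ constant.
\begin{enumerate}
\item[\rm(ii)] $\int_B|\nabla v-(\A v)_B|^p\varpi\le C\int_B|\D v|^p\varpi$ for all $v\in W^{1,p}(B,\varpi\,dx)$.
\item[\rm(iii)] For $g\in L^p(B,\varpi\,dx)$ there is $v\in W_0^{1,p}(B,\varpi\,dx)$ with $\dv v=g-(g)_B$ and $\int_B|\nabla v|^p\varpi\le C\int_B|g|^p\varpi$.
\item[\rm(iv)] If $p\ge2$ and $\nabla\pi=\dv H$ in $B$, then $[(\pi-(\pi)_B)/\sqrt\varpi]_{p,B}\le C[H/\sqrt\varpi]_{p,B}$.
\end{enumerate}
\end{lema}

Part (iv) follows from (iii) by duality. Indeed, $\varpi^{p'/2}$ is an $A_1$ weight, and the corresponding $v$ satisfies $\int_B(\pi-(\pi)_B)g=\int_BH:\nabla v$.

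The last tool is a special case of Shen's real-variable theorem, \cite[Theorem 4.2.3]{ShB} or \cite[Theorem 2.1]{ShW}. The method originates with Caffarelli--Peral \cite{CP}.

\begin{lema}\label{A-shen}
For every $C_1>1$ there are $\epsilon_1>0$ and $C_2$ with the following property. Let $\cF,f\in L^4(4B)$. Suppose that for each ball $\tilde B$ with $4\tilde B\subset4B$ there are functions $\cF_1,\cF_2$ with $|\cF|\le\cF_1+\cF_2$ on $2\tilde B$ and
\[
[\cF_1]_{2,2\tilde B}\le C_1[f]_{2,4\tilde B}+\epsilon_1[\cF]_{2,4\tilde B},\qquad [\cF_2]_{6,2\tilde B}\le C_1\big([\cF]_{2,4\tilde B}+[f]_{2,4\tilde B}\big).
\]
Then $[\cF]_{4,B}\le C_2\big([\cF]_{2,4B}+[f]_{4,4B}\big)$.
\end{lema}

\subsection{Derivation of the formulas used in Section 5.3}

\begin{lema}\label{A-id}
A smooth solution of \eqref{NS2} satisfies
\begin{equation}\label{id1}
\begin{split}
&\frac d{dt}\int\Big(\frac12\rho|\dot u|^2+\St:U^2\Big)+\int(\dot\St+d\,\St):\dot D\\
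&\qquad=3\mathcal I+\int\St:\big(U\,\D\dot u-\D\dot u\,U-2U^3\big).
\end{split}
\end{equation}
With $\Gamma=Q-Pd$ and $\Phi=\Phi(\psi)$, it also satisfies
\begin{equation}\label{id2}
\begin{split}
c_v\frac d{dt}\int\rho\theta\Phi+\kappa\int\Phi''\theta|\nabla\psi|^2={}&\kappa\int\Phi''\nabla\psi\cdot(2D-d\I)\nabla\theta\\
&+\int\big(\Phi'(\dot\Gamma+d\,\Gamma)+(\Phi-\psi\Phi')\Gamma\big).
\end{split}
\end{equation}
\end{lema}

\begin{proof}
Let $\mathfrak Dg=g_t+\dv(gu)=\dot g+dg$. For a function $g$ and a vector field $V$,
\[
\mathfrak D(\rho g)=\rho\dot g,\qquad \mathfrak D(\dv V)=\dv(\dot V+dV-UV).
\]
Put $W=\nabla\dot u=\dot U+U^2$. Applying $\mathfrak D$ to $\eqref{NS2}_2$ and testing with $\dot u$ gives
\[
\frac12\frac d{dt}\int\rho|\dot u|^2=-\int(\dot\St+d\,\St):(\dot D+U^2)+\int\St:(WU).
\]
Also,
\[
\frac d{dt}\int\St:U^2=\int(\dot\St+d\,\St):U^2+\int\St:(WU+UW-2U^3).
\]
The symmetric matrix $\St$ commutes with $D$, and the commutator of two skew matrices is skew. Hence $\St:(U\,\A\dot u-\A\dot u\,U)=0$, that is,
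\[
\St:(UW)=\St:(WU)+\St:(U\,\D\dot u-\D\dot u\,U).
\]
Adding the two time derivatives gives \eqref{id1}.

The material derivative of $\nabla\theta$ is $\nabla\dot\theta-U^t\nabla\theta$. Applying $\mathfrak D$ to $\eqref{NS2}_3$ therefore gives
\[
c_v\rho\ddot\theta=\kappa\dv\big(\nabla\dot\theta-(2D-d\I)\nabla\theta\big)+\dot\Gamma+d\,\Gamma .
\]
The material derivative of $\theta\Phi(\psi)$ is $\Phi'\ddot\theta+(\Phi-\psi\Phi')\dot\theta$. We multiply the last equation by $\Phi'$, multiply $\eqref{NS2}_3$ by $\Phi-\psi\Phi'$, add, and integrate. Since
\[
\nabla\Phi'\cdot\nabla\dot\theta+\nabla(\Phi-\psi\Phi')\cdot\nabla\theta=\Phi''\nabla\psi\cdot(\nabla\dot\theta-\psi\nabla\theta)=\Phi''\theta|\nabla\psi|^2,
\]
we obtain \eqref{id2}.
\end{proof}

The final inequality is of the kind used for the Korteweg term in \cite[Section 4]{GHMZ}.

\begin{lema}\label{A-grad}
Every smooth positive function $\theta$ on $\T^3$ satisfies
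\[
\int\theta^{-5/2}|\nabla\theta|^4\le C\int\theta^{-1/2}|\Delta\theta|^2 .
\]
\end{lema}

\begin{proof}
Denote the integrals on the left and on the right by $J_1$ and $J_2$, and put
\[
J_3=\int\theta^{-3/2}|\nabla\theta|^2\Delta\theta,\qquad J_4=\int\theta^{-3/2}\nabla\theta\cdot\nabla^2\theta\,\nabla\theta,\qquad J_5=\int\theta^{-1/2}|\nabla^2\theta|^2 .
\]
Integration by parts gives $J_3+2J_4=\frac32J_1$ and $J_5-J_2=\frac12(J_4-J_3)$. Hence
\[
0\le\int\theta^{-1/2}\Big|\nabla^2\theta-\frac{\nabla\theta\otimes\nabla\theta}\theta\Big|^2=J_5-2J_4+J_1=J_2+\frac14J_3-\frac18J_1 .
\]
Since $|J_3|\le(J_1J_2)^{1/2}$, the claim follows.
\end{proof}

\end{document}
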